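\documentclass[12pt, a4paper]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}
\title{Closed Geodesics on Manifolds of Finite Volume with Several Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we find closed geodesics on complete, non-compact Riemannian manifolds of finite volume, with no assumption on curvature or convexity at infinity. We show that an orientable 3-manifold of finite type has a closed geodesic for every such metric, provided its fundamental group is neither free nor a surface group. If it has at least three aspherical ends, there are infinitely many. In every dimension, we show that if $N$ is closed and non-positively curved, then a $C^\infty$-generic complete metric of finite volume on $N\times\bR$ has infinitely many closed geodesics.
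\end{abstract}

\section{Introduction}

V. Bangert asked whether every complete Riemannian manifold of finite volume contains a closed geodesic (see \cite{burns}, where the existence of infinitely many is posed as a harder problem). Our aim is to answer this question for most 3-manifolds of finite type, and to give a method that applies in all dimensions.

For surfaces the answer is positive. G. Thorbergsson \cite{thorbergsson} treated surfaces with at least three ends, and Bangert \cite{bangert} treated the remaining ones. C. B. Croke \cite{croke} bounded the length of a shortest closed geodesic in terms of the area. His estimates were improved by I. Beach and R. Rotman \cite{beachrotman}, whose paper is our starting point. These bounds depend on a special feature of dimension two: finite area produces short geodesic loops that cut off convex neighbourhoods of the ends, and a curve inside such a neighbourhood stays there as it is shortened.

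In higher dimensions finite volume provides no such barrier, and earlier results add a hypothesis at infinity. V. Benci and F. Giannoni \cite{benci} and L. Asselle and M. Mazzucchelli \cite{asselle} restrict the curvature or the conjugate points there, and also require homology of the free loop space in high degree. For manifolds with locally convex ends, G. R. Chambers, Y. Liokumovich, A. Nabutovsky and Rotman \cite{clnr} obtained geodesic nets, Beach \cite{beach} bounded their length, and A. Dey \cite{dey} obtained closed geodesics under topological conditions. Without such hypotheses, the standard tool is to minimize length in a free homotopy class that cannot leave a compact set. This gives nothing for $T^2\times\bR$. It also fails for manifolds with three ends, such as the interior of the boundary connected sum of two copies of $T^2\times[0,1]$, where every loop can be pushed into the end of genus two.

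In this article we replace convexity by winding. As in \cite{croke,beachrotman}, the co-area formula gives short loops far out in the ends, now in combination with M. Gromov's systolic inequality \cite{gromov}. A curve that runs around one of these loops many times is anchored in that end. We show that a closed curve anchored in two ends can be shortened to a \emph{local} minimum of length, even when its homotopy class escapes to infinity. Curves winding many times around an end already appear in Bangert's work on surfaces. Minimizing under constraints that turn out to be inactive is an idea from J. Mather's variational theory \cite{mather}, and our perturbation of the metric is of the kind used by R. Ma\~n\'e \cite{mane}.

We do not settle Bangert's question in dimension three completely. Manifolds with free fundamental group, such as $\bR^3$, are not covered. For surface groups we treat only generic metrics. We also prove no bound on the lengths of the geodesics.

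\section{Results}

Manifolds are smooth and connected. Closed geodesics are non-constant and are counted by their images. We write $\cG(M)$ for the space of complete Riemannian metrics of finite volume on $M$, with the strong (Whitney) $C^\infty$ topology.

\begin{defin}
A 3-manifold has finite type if it is the interior of a compact manifold $W$. Its ends correspond to the components of $\partial W$. An end is aspherical if the corresponding component is neither a sphere nor a projective plane.
\end{defin}

\begin{theorem}\label{three}
Suppose $M$ is a non-compact, orientable 3-manifold of finite type.
\begin{enumerate}
\item If $M$ has at least three aspherical ends, then every $g\in\cG(M)$ has infinitely many closed geodesics.
\item If $\pi_1(M)$ is neither free nor the fundamental group of a closed orientable surface, then every $g\in\cG(M)$ has a closed geodesic.
\item If $\pi_1(M)$ is not free, then the metrics with a closed geodesic contain an open and dense subset of $\cG(M)$.
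\end{enumerate}
\end{theorem}

We will deduce this from a theorem that holds in every dimension $n\geq2$.

\begin{defin}
Let $E\subset M^n$ be a connected, non-compact $n$-dimensional submanifold that is closed as a subset and has compact, connected boundary $N$. We call $E$ a strongly essential end if it is equipped with a smooth map $f:E\to X$ to a closed manifold of non-positive curvature such that $f_*[N]\neq0$ in $H_{n-1}(X;\bZ_2)$.

Two disjoint strongly essential ends $(E_1,f_1)$ and $(E_2,f_2)$ are independent if, whenever a loop $a$ in $E_1$ is freely homotopic in $M$ to a loop $b$ in $E_2$, both $f_1\circ a$ and $f_2\circ b$ are null-homotopic.
\end{defin}

For example, if $N$ is closed and non-positively curved, then both ends of $N\times\bR$ are strongly essential. They are not independent. By a \emph{line from $E_1$ to $E_2$} we mean a unit speed, globally minimizing geodesic $\tau:\bR\to M$ with $\tau(-t)\in E_1$ and $\tau(t)\in E_2$ for all large $t$. Lines that differ by a shift of the parameter are identified.

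\begin{theorem}\label{general}
Suppose $M$ has two disjoint strongly essential ends $E_1,E_2$, and let $g\in\cG(M)$.
\begin{enumerate}
\item If $E_1$ and $E_2$ are independent, then $g$ has infinitely many closed geodesics.
\item The same holds if there are only finitely many lines from $E_1$ to $E_2$.
\item In all cases there is a smooth, compactly supported function $\psi\geq0$ such that $(1+s\psi)^2g$ has infinitely many closed geodesics for every $s>0$.
\item For every $m$, the metrics with at least $m$ closed geodesics contain an open and dense subset of $\cG(M)$.
\end{enumerate}
\end{theorem}

The proof has three steps. In Section \ref{secexc} we construct, in each end, a path that winds so efficiently that unwinding it by a bounded amount saves almost no length. In Section \ref{secloops} we join two such paths by bridges to form a closed curve. This curve can escape only if its bridges slide a long way, carrying winding from one end to the other, and independence forbids this. In Section \ref{secpin} we show that the bridges converge to lines, so that they can be held in place by a small conformal change. The theorems are assembled in Section \ref{secmain}.

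Until Section \ref{secmain} we fix $M$, $g$ and the ends $f_i:E_i\to X_i$, with $N_i=\partial E_i$. Paths are Lipschitz, and $L$ denotes length with respect to $g$.

\subsection{Efficient Excursions}\label{secexc}

For a path $\alpha$ in $E_i$, define its \emph{winding} $w(\alpha)$ to be the distance between the endpoints of a lift of $f_i\circ\alpha$ to the universal cover of $X_i$. The winding is invariant under reversal and under homotopies in $E_i$ that fix the endpoints. It is subadditive under concatenation and continuous under uniform convergence. Since $M$ is complete, for every $T$ there is a constant $C(T)$ such that
\begin{equation}\label{local}
w(\alpha)\leq C(T)\quad\text{whenever}\quad L(\alpha)\leq T\ \text{ and }\ d(\alpha,N_i)\leq T.
\end{equation}
An \emph{excursion} in $E_i$ is a path in $E_i$ with both endpoints on $N_i$.

We use the systolic inequality in the following form \cite[Section 1.2 and Appendix 2]{gromov}. Suppose $\Sigma^k$ is a closed Riemannian manifold and $f$ maps it to an aspherical space, with $f_*[\Sigma]\neq0$ in homology with $\bZ_2$ coefficients. Then $\Sigma$ contains a loop of length at most $C_k\vol(\Sigma)^{1/k}$ whose image under $f$ is not null-homotopic. The next lemma is the only place where finite volume is needed.

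\begin{lemma}\label{cheap}
For every $\epsilon>0$ there are excursions $\alpha$ in $E_i$ of arbitrarily large winding with $L(\alpha)\leq\epsilon w(\alpha)$.
\end{lemma}

\begin{proof}
Let $h$ be a smooth proper function on $M$ with $|\nabla h|\leq2$, obtained by smoothing the distance from a point. By the co-area formula, the volumes of the sets $\Sigma_t=E_i\cap h^{-1}(t)$ have finite integral. Hence there are regular values $t>\max_{N_i}h$ for which $\vol(\Sigma_t)$ is as small as we like. Such a $\Sigma_t$ is homologous to $N_i$ in $E_i$, so the systolic inequality applies to one of its components.

Let $s_0$ be the length of a shortest non-contractible loop in $X_i$. We obtain a loop $v$ in $E_i$ with $L(v)<\epsilon s_0/2$ such that $f_i\circ v$ is not null-homotopic. Join $N_i$ to the base point of $v$ by a path $\zeta$ in $E_i$, and put $\alpha=\zeta v^m\zeta^{-1}$. Because $X_i$ has non-positive curvature, the $m$-th power of a non-trivial deck transformation moves every point by at least $ms_0$. Thus $w(\alpha)\geq ms_0$, while $L(\alpha)\leq 2L(\zeta)+m\epsilon s_0/2$. Now take $m$ large.
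\end{proof}

We fix the constants
\[
D=\max\{d(x,y)\mid x\in N_1,\ y\in N_2\},\qquad c=2D+5,\qquad w_*=C(c+1)+1.
\]
Let $j$ be an integer with $j^2\geq w_*$, and put $\epsilon=1/(4j^2)$. Consider the excursions $\alpha$ in $E_i$ with
\[
w(\alpha)\geq w_*\qquad\text{and}\qquad L(\alpha)\leq\epsilon w(\alpha)+c.
\]
This family is non-empty by Lemma \ref{cheap}. By the Arzel\`a--Ascoli theorem it has a shortest member $a_i$. Put $\lambda_i=L(a_i)$ and $W_i=w(a_i)$. These depend on $j$, while $D$, $c$ and $w_*$ do not.

By the choice of $w_*$ we have $c+1<\lambda_i\leq\epsilon W_i+c$. Therefore $W_i>4j^2$, and by \eqref{local} we have $\lambda_i\to\infty$ as $j\to\infty$. The minimality of $a_i$ says that every excursion $\alpha$ in $E_i$ with $w(\alpha)\geq w_*$ satisfies
\begin{equation}\label{min}
L(\alpha)\geq\min\{\lambda_i,\ \epsilon w(\alpha)+c\}.
\end{equation}

The additive constant $c$ makes it costly to divide an excursion into two. As a result, efficient excursions keep away from $N_i$.

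\begin{lemma}\label{excursion}
Let $\alpha$ be an excursion in $E_i$.
\begin{enumerate}
\item If $w(\alpha)\geq W_i-2j^2$, then $L(\alpha)\geq\lambda_i-\frac12$.
\item Suppose $w(\alpha)\geq W_i-j^2$ and $L(\alpha)\leq\lambda_i+c-3$. Then every point of $\alpha$ at arc length at least $c$ from both endpoints is at distance greater than $1$ from $N_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $w(\alpha)>2j^2\geq w_*$ and $\epsilon w(\alpha)+c\geq\lambda_i-\frac12$, so the claim follows from \eqref{min}.

For the second, suppose that such a point $x$ has $d(x,N_i)\leq1$. Cut $\alpha$ at $x$ and extend both pieces along a shortest path from $x$ to $N_i$. This gives excursions $\alpha',\alpha''$, each of length at least $c$, with
\[
L(\alpha')+L(\alpha'')\leq L(\alpha)+2\leq\lambda_i+c-1,\qquad w(\alpha')+w(\alpha'')\geq W_i-j^2.
\]
Each of them has length at most $\lambda_i-1$, so each has winding less than $W_i-2j^2$ by the first part. Consequently each has winding greater than $j^2\geq w_*$. Applying \eqref{min} to both gives
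\[
L(\alpha')+L(\alpha'')\geq\epsilon(W_i-j^2)+2c\geq\lambda_i+c-\tfrac14,
\]
which is a contradiction.
\end{proof}

\subsection{Loops Through Two Ends}\label{secloops}

\begin{defin}
A marked loop is a closed curve divided by four marked points into arcs $\alpha_1\sigma\alpha_2\sigma'$, where $\alpha_i\subset E_i$. We call $\sigma$ and $\sigma'$ its bridges. The marking is normalized if $\alpha_1$ and $\alpha_2$ are excursions. In that case the loss of the loop is $\max_i\,(W_i-w(\alpha_i))$.
\end{defin}

Any marking can be normalized by prolonging $\alpha_i$ along the bridges until it first reaches $N_i$. If the bridges have length at most $T$, this changes each winding by at most $2C(T)$.

Put $\Lambda=\lambda_1+\lambda_2$. Joining the endpoints of $a_1$ to those of $a_2$ by shortest paths gives a normalized marked loop $\gamma^0$ of loss zero and length at most $\Lambda+2D$.

\begin{lemma}\label{shape}
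A normalized marked loop of loss at most $j^2$ has length at least $\Lambda-1$. If its length is at most $\Lambda+2D+1$, then its bridges have total length at most $c$, and every point of $\alpha_i$ at arc length at least $c$ from both endpoints is at distance greater than $1$ from $N_1\cup N_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{excursion}, $L(\alpha_i)\geq\lambda_i-\frac12$ for $i=1,2$. Under the upper bound on the length, the bridges therefore have total length at most $2D+2$, and $L(\alpha_i)\leq\lambda_i+2D+\frac32\leq\lambda_i+c-3$. So the second part of Lemma \ref{excursion} applies. Finally, a path from $E_i$ to the other end must meet $N_i$.
\end{proof}

Call two marked loops \emph{equivalent} if they are homotopic through marked loops. No bound on lengths is imposed during the homotopy.

\begin{lemma}\label{slide}
Suppose $E_1$ and $E_2$ are independent. There is a constant $C'$ with the following property. If two normalized marked loops are equivalent and all their bridges have length at most $4c$, then the windings of their excursions in $E_i$ differ by at most $C'$.
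\end{lemma}

\begin{proof}
The homotopy carries a bridge $\sigma$ to a bridge $\bar\sigma$, moving its endpoints along paths $a\subset E_1$ and $b\subset E_2$. Orienting the bridges from $E_1$ to $E_2$, we have $\bar\sigma\simeq a^{-1}\sigma b$ with fixed endpoints. The excursions change, up to homotopy in their ends, by concatenation with the tracks of their endpoints. Thus it is enough to bound $w(a)$ and $w(b)$.

Fix $x_i\in N_i$. After adding paths of bounded length in $N_1$ and $N_2$, we may assume that $\sigma$ and $\bar\sigma$ run from $x_1$ to $x_2$ and that $a$ and $b$ are loops. Paths of bounded length from $x_1$ to $x_2$ fall into finitely many homotopy classes. Suppose that two pairs $(a,b)$ and $(a_0,b_0)$ occur for the same classes of $\sigma$ and $\bar\sigma$. Then $a_0a^{-1}\sigma\simeq\sigma b_0b^{-1}$, so $a_0a^{-1}$ is freely homotopic to $b_0b^{-1}$. By independence, $w(a)=w(a_0)$ and $w(b)=w(b_0)$. Hence $w(a)$ and $w(b)$ take only finitely many values.
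\end{proof}

\begin{lemma}[The independent case]\label{independent}
If $E_1$ and $E_2$ are independent, then $g$ has infinitely many closed geodesics.
\end{lemma}

\begin{proof}
Take $j$ so large that $j^2\geq C'$ and $\lambda_i>2c+3$. Let $\cS$ be the set of marked loops that are equivalent to $\gamma^0$ and whose bridges each have length at most $4c$. All of these loops meet $N_1$, and uniformly close marked loops are equivalent. By the Arzel\`a--Ascoli theorem, $\cS$ has a shortest member $\gamma$, and we may take it to be normalized. Its length is at most $\Lambda+2D$. By Lemma \ref{slide} its loss is at most $j^2$, so Lemma \ref{shape} applies.

For $t\in[c,c+1]$, move each marked point into the adjacent excursion by arc length $t$. The new bridges have length at most $c+2(c+1)\leq4c$, so the new marked loop still belongs to $\cS$. Its arcs in the ends now lie in $\inter E_1$ and $\inter E_2$. Given any point of $\gamma$, choose $t$ so that this point is not marked. Replacing a sufficiently short arc around the point by a minimizing geodesic gives another member of $\cS$. Thus $\gamma$ minimizes length near each of its points, and so it is a closed geodesic.

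It remains to see that these geodesics are not iterates of finitely many. The part of $\gamma$ outside $\inter(E_1\cup E_2)$ has length at most $8c$, and each period of $\gamma$ contributes at least $d(N_1,N_2)>0$ to this length. So the multiplicity of $\gamma$ is bounded independently of $j$. On the other hand, $L(\gamma)\geq\Lambda-1\to\infty$.
\end{proof}

\subsection{Pinning the Bridges}\label{secpin}

We now drop the assumption of independence. For $0\leq r\leq j^2$, let $m_j(r)$ be the least length of a normalized marked loop of loss at most $r$. This minimum is attained and is non-increasing in $r$. By Lemma \ref{shape} and comparison with $\gamma^0$,
\[
\Lambda-1\leq m_j(r)\leq\Lambda+2D.
\]
By the pigeonhole principle there is some $r_j\in\{0,j,2j,\dots,j^2-j\}$ with $m_j(r_j)-m_j(r_j+j)\leq(2D+1)/j$. Let $\gamma_j$ realize $m_j(r_j)$. Then every normalized marked loop $\beta$ of loss at most $r_j+j$ satisfies
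\begin{equation}\label{flat}
L(\beta)\geq L(\gamma_j)-\frac{2D+1}{j}.
\end{equation}

Call a sequence of normalized marked loops $\beta_j$ \emph{almost minimal} if, as $j\to\infty$, the loss of $\beta_j$ is at most $r_j+O(1)$ and $L(\beta_j)\leq L(\gamma_j)+o(1)$. Here $j$ may run through a subsequence. Lemma \ref{shape} applies to such a sequence for large $j$, and $\{\gamma_j\}$ is itself almost minimal.

\begin{lemma}\label{lines}
Let $\{\beta_j\}$ be almost minimal. Parametrize $\beta_j$ periodically by arc length, with time zero at the start of the bridge $\sigma$. Then a subsequence converges locally uniformly to a line from $E_1$ to $E_2$. Starting from $\sigma'$ instead, one obtains a line from $E_2$ to $E_1$.
\end{lemma}

\begin{proof}
The curves are 1-Lipschitz and $\beta_j(0)\in N_1$, so a subsequence converges to a curve $\tau$. Fix $T>c$. For large $j$, the point $\beta_j(-T)$ lies on $\alpha_1$ and $\beta_j(T)$ lies on $\alpha_2$. Replace $\beta_j|_{[-T,T]}$ by a shortest path, regard that path as a bridge, and normalize. The loss increases by at most $C(T)+C(2T)$, so for large $j$ it is still at most $r_j+j$. By \eqref{flat}, the replacement saves only $o(1)$ in length. Therefore $d(\tau(-T),\tau(T))=2T$, with $\tau(-T)\in E_1$ and $\tau(T)\in E_2$. The argument for $\sigma'$ is identical.
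\end{proof}

\begin{lemma}[The pinned case]\label{pinned}
There is a smooth, compactly supported function $\psi\geq0$ such that, for every $s>0$, the metric $g_s=(1+s\psi)^2g$ has infinitely many closed geodesics that are local minima of length. If there are only finitely many lines from $E_1$ to $E_2$, the same is true for $s=0$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the two bridges of $\gamma_j$ give limit lines $\tau$ and $\tau'$. If there are finitely many lines from $E_1$ to $E_2$, let $Z$ be the union of their images. Otherwise let $Z=\tau\cup\tau'$. Two lines with different images meet at most once, so $Z$ is a closed set that is a smooth curve away from finitely many points.

Let $U$ be the open 1-neighbourhood of $N_1\cup N_2$. Choose a point $p_1\in U$ on $\tau$ shortly before $\tau$ first meets $N_1$, and a point $p_2\in U$ on $\tau$ shortly after it last meets $N_2$. Then the half-line of $\tau$ running from $p_i$ into $E_i$ lies in $\inter E_i$. Choose $p_1'\in E_1$ and $p_2'\in E_2$ on $\tau'$ in the same way. We may assume that all four are smooth points of $Z$. Take $\rho>0$ so small that, for each of the four points $p$, the closed ball $B(p,2\rho)$ is convex, lies in $U\cap\inter(E_1\cup E_2)$, and meets $Z$ in a single diameter.

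Let $\psi\geq0$ be a smooth function with compact support in $U$ that vanishes on $Z$ and is positive on each $B(p,2\rho)\setminus Z$. Length with respect to $g_s$ is given by $L_s(\gamma)=L(\gamma)+s\int_\gamma\psi$. By Lemma \ref{shape}, $\gamma_j$ meets $U$ only within bounded arc length of its bridges, and there it converges to $Z$. Hence
\begin{equation}\label{cost}
L_s(\gamma_j)=L(\gamma_j)+o(1).
\end{equation}

We next set up a constrained minimization. Trim pieces of bounded length from the excursions of $\gamma_j$, so that the endpoints of the remaining arcs $\hat\alpha_i$ converge to $p_i$ and $p_i'$. Let $\cS_j$ be the set of marked loops whose marked points lie in the respective closed balls $B(p,\rho)$, and whose arc in $E_i$ is homotopic to $\hat\alpha_i$ through paths in $E_i$ with endpoints in these balls. The bridges are unconstrained. For large $j$ the set $\cS_j$ contains $\gamma_j$ with its new marking. Fix $s$ as in the statement. By the Arzel\`a--Ascoli theorem, $L_s$ attains its minimum on $\cS_j$ at some $\beta_j$.

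The bridges of $\beta_j$ are shortest paths for $g_s$, so their lengths are bounded. The windings of its other two arcs differ from those of the $\hat\alpha_i$ by a bounded amount. Thus, once normalized, $\beta_j$ has loss at most $r_j+O(1)$. From \eqref{flat} and \eqref{cost} we obtain
\[
L(\gamma_j)-o(1)\leq L(\beta_j)\leq L(\beta_j)+s\int_{\beta_j}\psi\leq L(\gamma_j)+o(1).
\]
So $\{\beta_j\}$ is almost minimal and $s\int_{\beta_j}\psi\to0$. Pass to a further subsequence, and let $\bar\tau$ and $\bar\tau'$ be the limit lines given by Lemma \ref{lines}.

The line $\bar\tau$ meets $B(p_1,\rho)$. If $s>0$, then $\psi$ vanishes along $\bar\tau$. If $s=0$, then $\bar\tau\subset Z$ by the choice of $Z$. In both cases $\bar\tau\cap B(p_1,2\rho)\subset Z$, so $\bar\tau$ shares an arc with $\tau$. Both are lines from $E_1$ to $E_2$, and therefore $\bar\tau=\tau$. In the same way, $\bar\tau'=\tau'$.

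It follows that we can slide the marked points of $\beta_j$ along $\beta_j$, inside the balls $B(p,2\rho)$, to points that converge to the four centres. For large $j$ the result is again a member of $\cS_j$. We claim that its arc in $E_i$ avoids $N_i$. The initial and final pieces of length $c$ converge to parts of the half-lines in $\inter E_i$ chosen above. The remainder lies at arc length at least $c$ from the endpoints of the normalized excursion, so it avoids $N_i$ by Lemma \ref{shape}.

Thus, for large $j$, the marked points lie in the interiors of their balls and the two arcs lie in the interiors of the ends. Every closed curve uniformly close to $\beta_j$ therefore belongs to $\cS_j$. Hence $\beta_j$ is a local minimum of $L_s$, and in particular it is a closed geodesic of $g_s$. These geodesics follow $\tau$ for longer and longer times, so no compact set contains all of them. They therefore have infinitely many different images.
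\end{proof}

\subsection{Main Theorems}\label{secmain}

\begin{proof}[Proof of Theorem \ref{general}]
The first three statements are Lemmas \ref{independent} and \ref{pinned}. For the fourth, note that $g_s\to g$ in $\cG(M)$ as $s\to0$, because $\psi$ has compact support. Fix $s>0$ and take $m$ of the geodesics given by Lemma \ref{pinned}. Their index forms are positive semi-definite.

Choose a smooth, compactly supported $\phi\geq0$ that vanishes on these geodesics and whose Hessian is positive definite in the normal directions along a short arc of each. For $t>0$ they remain geodesics of $(1+t\phi)^2g_s$, and the index form increases by $t\int\operatorname{Hess}\phi(V,V)$. A normal field in the kernel of the new form is thus a Jacobi field of $g_s$ that vanishes on an arc, and so it is zero. The $m$ geodesics are now non-degenerate. By the implicit function theorem they persist, with distinct images, for all nearby metrics. Since $s$ and $t$ can be arbitrarily small, the statement follows.
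\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Write $M=\inter W$. A small collar of an aspherical component $F$ of $\partial W$ gives a strongly essential end. For the map $f$ we take the projection to $F$ followed by a map of degree one onto a flat torus.

(1) We use homology with coefficients in $\bQ$. By duality, $\dim H_1(W)$ is at least the total genus of $\partial W$, and hence at least three. There are two cases.

Suppose first that no component of $\partial W$ carries all of $H_1(W)$. The components then carry finitely many proper subspaces, and there are infinitely many pairwise non-proportional integral classes outside these subspaces. A loop in such a class cannot lie in a collar of $\partial W$, so it meets a fixed compact set. Each class therefore contains a shortest loop. These loops are closed geodesics with distinct images.

Suppose instead that $H_1(F_0)\to H_1(W)$ is onto for some component $F_0$, and let $F'=\partial W\setminus F_0$. Then $H_1(W,F_0)=0$, and Lefschetz duality gives
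\[
H_2(W,F')\cong H^1(W,F_0)=0.
\]
Hence $H_1(F')\to H_1(W)$ is injective. By hypothesis $F'$ has two aspherical components $F_1$ and $F_2$. If a loop in $F_1$ is freely homotopic in $W$ to a loop in $F_2$, then each is null-homologous in its own surface, and so their images in the torus are null-homotopic. The two ends are therefore independent, and the first part of Theorem \ref{general} applies.

(2) and (3). If some loop is not freely homotopic into $\partial W$, then minimizing length in its class gives a closed geodesic for every complete metric. Otherwise we use a theorem of M. Brin, K. Johannson and P. Scott \cite{bjs}: if every loop in a compact orientable 3-manifold $W$ is freely homotopic into $\partial W$, then $\pi_1(F_0)\to\pi_1(W)$ is onto for some component $F_0$ of $\partial W$. In this situation the loop theorem and the characterization of products \cite[Chapters 4 and 10]{hempel} show that $W$ is a compression body, up to punctures and homotopy sphere summands. In particular, $\pi_1(W)$ is the free product of a free group and the fundamental groups of the other boundary components.

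If $\pi_1(W)$ is not free, then one of these other components, say $F_1$, is aspherical, and so is $F_0$. The last part of Theorem \ref{general} now proves (3).

If $\pi_1(W)$ is not a surface group either, then $\pi_1(W)=\pi_1(F_1)*H$, where $H$ is a non-trivial free product of infinite cyclic groups and orientable surface groups. Hence there is a surjection $\pi_1(W)\to\bZ_2$ that is trivial on $\pi_1(F_1)$. The boundary of the corresponding double cover contains two copies of $F_1$ and a cover of $F_0$. This cover has at least three aspherical ends, and the lifted metric is complete and of finite volume. By (1) it has closed geodesics, and their projections to $M$ prove (2).
\end{proof}

\begin{corollary}
Suppose $M$ is a non-orientable 3-manifold of finite type with at least three aspherical ends. Then every $g\in\cG(M)$ has infinitely many closed geodesics.
\end{corollary}

\begin{proof}
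The orientable double cover also has at least three aspherical ends, so Theorem \ref{three} applies to it. At most two of its closed geodesics project to any given closed geodesic of $M$.
\end{proof}

\end{document}
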